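# Key Generation Using Two-Way Public Discussion: Undecidability of Positive Capacity

Claude

*Autonomous unpublished manuscript*

***Abstract*—We study whether two terminals observing a finite memoryless source can generate a secret key at a positive rate, given an eavesdropper with side information and unlimited two-way public discussion. We prove that this question is undecidable. It remains undecidable for fixed alphabets, on a single line segment of sources along which only the eavesdropper's channel varies. As a consequence, the sources of zero capacity admit no single-letter description, and the block length needed for advantage distillation has no computable bound.**

**The proof assigns a classical source to a finite list of algebraic relations. If the relations have a suitable operator solution, the eavesdropper can estimate Alice's key as well as Bob can, whatever the protocol. If the relations imply 1 = 0, we turn the derivation into a protocol of positive rate.**

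## I. Introduction

In the source model of Maurer [2] and of Ahlswede and Csiszár [3], Alice, Bob and Eve observe dependent memoryless sequences $X_a^n$, $X_b^n$ and $X_e^n$. Alice and Bob talk over a public channel and try to agree on a key that is hidden from Eve. Chou, Draper and Sayeed [1] considered sources that are excited by a known signal, as happens when a reciprocal wireless channel is sounded. For one-way discussion they found the secret key capacity and, for Rayleigh fading, the minimum energy per key bit.

A two-way discussion can produce a key where a one-way discussion cannot [2]. The first question to ask about a source is therefore whether its two-way capacity is positive. This question precedes those of rate, exponent and energy, and it has been studied since 1993 [2], [4]–[6]. The known necessary and sufficient conditions involve blocks of unbounded length. The lack of a single-letter condition is noted in [8].

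In this paper we show that no such condition exists, and that no algorithm can take its place. For every recursively enumerable set of integers we construct a segment of sources $p_\lambda$ such that $p_{2^{-m}}$ has positive capacity exactly when $m$ is in the set. The negative instances have capacity exactly zero.

### A. Related work

Orlitsky and Wigderson [4] and Gohari, Günlü and Kramer [6] gave multi-letter conditions for positivity. The condition of [6] is that, for some $n$, there are disjoint sets $\mathcal A_1,\mathcal A_2$ of Alice's sequences and disjoint sets $\mathcal B_1,\mathcal B_2$ of Bob's sequences such that

$$\sum_{z^n}\sqrt{p_{11}(z^n)\,p_{22}(z^n)}>\sqrt{p_{12}\,p_{21}}. \tag{1}$$

Here $p_{ij}(z^n)=\Pr(X_a^n\in\mathcal A_i,X_b^n\in\mathcal B_j,X_e^n=z^n)$, and $p_{ij}$ is its sum over $z^n$.

Zero capacity is usually certified by an upper bound [5], [7]. Maurer and Wolf [5] conjectured that the intrinsic information decides positivity. Pauwels, Gisin and Renner [9] recently disproved this. Exact thresholds for several sources with a quantum eavesdropper are found in [10], [11].

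Several of our tools have antecedents. The operator model of Definition 5 is a classical, possibly infinite-dimensional, analogue of the certificates for quantum states in [12], [13]; the latter work builds on a certificate of Faisal. Constructing Eve's estimator from operators is also the method of [10], [11]. Theorem 4 is a second-order form of (1), and its protocol is the swapping construction of [6]. Group theory was used to prove undecidability for quantum correlations by Slofstra [14], and for fixed alphabets by Fu, Miller and Slofstra [15]. Our main technical contribution is Theorem 2, which converts an algebraic derivation of any length into a classical key agreement protocol.

### B. Paper outline

Section II gives the definitions, Section III states the results, and Section IV discusses them. The proofs are in Section V, with two lemmas deferred to the appendices. Section VI concludes.

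### C. Notation

Logarithms are natural, and $\delta_x$ is the unit mass at $x$. The sum of the entries of a signed measure $\rho$ is $\operatorname{mass}(\rho)$. For a signed measure $d$ and a nonnegative measure $p$, let

$$\chi(d\,|\,p)=\sum_z d(z)^2/p(z),\qquad 0/0=0 .$$

This quantity decreases in $p$ and, by the Cauchy–Schwarz inequality, is subadditive in the pair $(d,p)$. A *tracial algebra* is a von Neumann algebra with a faithful normal tracial state $\tau$.

## II. Two-Way Key Generation: Models and Definitions

### A. Source and System Model

A source is a distribution $p(x,y,z)$ of $(X_a,X_b,X_e)$ on finite alphabets. It is an excited memoryless source, in the sense of [1], with a single state. We identify a nonzero nonnegative array $W(x,y,z)$ with its normalization. For real functions $f$ and $g$ on Alice's and Bob's strings of a common length, we define a signed measure on Eve's strings by

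$$[f,g](z^n)=\sum_{x^n,y^n}f(x^n)g(y^n)\prod_{l}W(x_l,y_l,z_l).$$

Inside these brackets a string stands for the unit mass at that string.

*Definition 1:* In a *two-way key generation system*, Alice and Bob have independent private randomness and exchange finitely many public messages. Each message depends on the sender's observations, the sender's randomness and the earlier messages. With $\Phi$ denoting the transcript, they then compute keys $K_a,K_b\in\mathcal K$ in the same manner.

### B. Performance Measures

*Definition 2:* A rate $R$ is *achievable* if, for every $\epsilon>0$ and all large $n$, some system satisfies

$$H(K_a)>\max\{nR,\log|\mathcal K|\}-n\epsilon,\qquad I(K_a;X_e^n,\Phi)<n\epsilon,\qquad \Pr(K_a\ne K_b)<\epsilon .$$

The supremum of the achievable rates is the capacity $C_{\rm K}(p)$.

*Definition 3:* A *single-letter criterion* for given alphabets is a first-order formula in the entries of $p$, built from real constants, $+$, $\times$, $<$, $\exp$ and quantifiers over the reals.

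This definition is broad. It covers any comparison of Shannon or Rényi quantities, with finitely many nested suprema and infima over auxiliary variables of bounded cardinality. It also covers such expressions on any fixed number of letters.

### C. Presentations and Operator Models

*Definition 4:* A *quadratic presentation* consists of a finite set $\mathcal S$ of letters and finitely many relations

$$\sum_{s,s'\in\mathcal S_1,\ s\ne s'}c(s,s')\,ss'=0,\qquad \mathcal S_1=\mathcal S\cup\{1\}, \tag{2}$$

with rational coefficients. It *collapses* if $1=0$ in the real algebra generated by $\mathcal S$ subject to (2) and $s^2=1$. An *orthonormal realization* is a solution of (2) by self-adjoint unitaries in a tracial algebra, with $\tau(ss')=0$ for all distinct $s,s'\in\mathcal S_1$.

*Definition 5:* An *operator model* for $W$ consists of a real Hilbert space, a vector $\xi$, vectors $e_z$ with $\langle e_z,\xi\rangle=1$, and bounded positive semidefinite operators $A_x,B_y$ with $A_xB_y=B_yA_x$. For all $x,y$ and all vectors $\eta$, we require

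$$\sum_zW(x,y,z)\langle e_z,\eta\rangle^2\le\langle\eta,A_xB_y\eta\rangle,\quad\text{with equality at }\eta=\xi. \tag{3}$$

## III. Main Results

### A. Undecidability

*Theorem 1:* Let $\mathcal N$ be a recursively enumerable set of positive integers. There are rational sources $p_0,p_1$, on the same finite alphabets and with the same $(X_a,X_b)$-marginal, such that $p_\lambda=(1-\lambda)p_0+\lambda p_1$ satisfies, for every $m\ge1$,

$$C_{\rm K}(p_{2^{-m}})>0\iff m\in\mathcal N .$$

*Corollary 1:* There are fixed finite alphabets on which deciding whether a rational source has $C_{\rm K}>0$ is equivalent to the halting problem. On these alphabets, no computable function of the source bounds the smallest block length at which (1) holds, when such a length exists.

*Corollary 2:* There are fixed finite alphabets on which no single-letter criterion describes the set $\{p:C_{\rm K}(p)=0\}$. In particular, no single-letter upper or lower bound vanishes exactly on this set.

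### B. Sources Built from Presentations

Theorem 1 is derived from the following reduction.

*Theorem 2:* From a quadratic presentation one can compute a rational source $p$ with these properties.

1. If the presentation has an orthonormal realization, then $C_{\rm K}(p)=0$.
2. If the presentation collapses, then $C_{\rm K}(p)>0$.
3. If the coefficients in (2) are rational affine functions of $\lambda\in[0,1]$, then $p$ can be taken to be rational affine in $\lambda$, with fixed alphabets and a fixed $(X_a,X_b)$-marginal.

### C. Two Tests

The first two parts of Theorem 2 use the following tests, which apply to any source.

*Theorem 3:* If $W$ has an operator model, then every two-way system satisfies $H(K_a|X_e^n,\Phi)\le H(K_a|K_b)$. Hence $C_{\rm K}=0$.

*Theorem 4:* Suppose that, for some block length, there are strictly positive functions $a,b$ and real functions $f,g$ with

$$\chi\big([f,b]+[a,g]\ \big|\ [a,b]\big)<4\operatorname{mass}[f,g]. \tag{4}$$

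Then $C_{\rm K}>0$.

## IV. Discussions

### A. One-Way Discussion and Energy per Key Bit

By the formula of [3], the one-way capacity is zero exactly when Eve's channel from $X_a$ is less noisy than Bob's. That property is a family of $\chi^2$ inequalities [17], so it is decidable by Tarski's procedure. The undecidability is thus caused by allowing Bob to speak.

Consider also an excited source with two states. The first costs nothing and has constant outputs. The second has unit cost and produces $p$. With two-way discussion the minimum energy per key bit is $(\log2)/C_{\rm K}(p)$. By Corollary 1, it is undecidable whether this energy is finite.

### B. How a Derivation Becomes a Protocol

The protocol rests on a dimension count. In a tracial algebra, let $\Pi_c$ be projections below a projection $F$, with $\sum_c\tau(\Pi_c)<\tau(F)$. Then $F$ cannot be written as $\sum_c(\Pi_cV_c+U_c\Pi_c)$. To see this, multiply on both sides by the nonzero projection $F-\bigvee_c\Pi_c$.

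We take the $\Pi_c$ from the $N-1$ edges of a tree with $N$ nodes. A derivation of $1=0$ supplies the forbidden identity at the level of formal products. The source contains extra symbols that make such identities invisible to Eve. The deficit of one edge then gives the strict inequality (4).

### C. Scope

Our alphabets are very large, and we give no useful lower bound on the positive rates. The results do not exclude explicit criteria for particular families, such as binary or Gaussian sources. We also do not claim that every source of zero capacity has an operator model.

## V. Proofs of Main Results

### A. Proof of Theorem 1

We use the following normal form, proved in Appendix A.

*Lemma 1:* From a finite list of noncommutative polynomials with rational coefficients one can construct a quadratic presentation as follows. If the polynomials have a common zero consisting of contractions in a tracial algebra, the presentation has an orthonormal realization. If they generate the unit ideal, it collapses. For a fixed list of monomials, its letters are fixed and its coefficients are rational affine functions of the given ones.

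By Lemma 1 and Theorem 2, it suffices to give polynomial relations, affine in $\lambda$, with two properties at $\lambda=2^{-m}$. They must imply $1=0$ when $m\in\mathcal N$, and they must have a solution in contractions when $m\notin\mathcal N$.

*1) The relations:* Let $\mathsf w_m$ be the commutator of $\mathsf a$ and $\mathsf t^m\mathsf b\mathsf t^{-m}$, and let

$$G_0=\langle\mathsf a,\mathsf b,\mathsf t\mid \mathsf w_m=1,\ m\in\mathcal N\rangle .$$

This group is the semidirect product with $\mathbb Z$ of the group generated by $\mathsf a_i,\mathsf b_j$ $(i,j\in\mathbb Z)$, in which $\mathsf a_i$ and $\mathsf b_j$ commute for $j-i\in\mathcal N$. If $m\notin\mathcal N$, the latter group retracts onto the free group on $\mathsf a_0,\mathsf b_m$, so $\mathsf w_m$ has infinite order.

Higman's theorem [19] states that a finitely generated, recursively presented group embeds in a finitely presented group. Let $G\supseteq G_0$ be such a group, with $\mathsf a,\mathsf b,\mathsf t$ among its generators.

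Our variables are the generators of $G$, three further variables $\mathsf h,\mathsf y,\mathsf u$, inverses for all of these, and $\mathsf p,\mathsf v,\mathsf n,\mathsf g,\mathsf x$. Write $\mathsf n'=\mathsf u\mathsf n\mathsf u^{-1}$ and $\mathsf g'=\mathsf u\mathsf g\mathsf u^{-1}$, and let $\mathsf w$ be the commutator of $\mathsf a$ and $\mathsf h\mathsf b\mathsf h^{-1}$. We impose:

- the relators of $G$ and the relations defining the inverses;
- $\mathsf p^2=\mathsf p$, $\mathsf v^2=1$, $\mathsf v\mathsf p\mathsf v=1-\mathsf p$ and $\mathsf y\mathsf w=-\mathsf w\mathsf y$;
- $\mathsf u,\mathsf p,\mathsf v$ commute with $\mathsf t,\mathsf h$, and $\mathsf n',\mathsf g'$ commute with $\mathsf p,\mathsf v$;
- the three equations

$$\mathsf n=\mathsf p+\tfrac12(1-\mathsf p)\mathsf n',\qquad \mathsf g=\mathsf p+(1-\mathsf p)\mathsf t\mathsf g',\qquad (\mathsf n-\lambda)\mathsf x=\tfrac\lambda4(\mathsf g-\mathsf h). \tag{5}$$

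*2) Collapse for $m\in\mathcal N$:* Let $\mathcal A$ be the algebra so defined. We claim that for all $k\ge0$,

$$\mathsf t^k\mathsf g-\mathsf h\in(\mathsf n-2^k\lambda)\mathcal A. \tag{6}$$

For $k=0$ this is in (5). Multiplying (6) on the left by $1-\mathsf p$ gives

$$(1-\mathsf p)(\mathsf t^{k+1}\mathsf g'-\mathsf h)\in(\mathsf n'-2^{k+1}\lambda)\mathcal A .$$

Conjugation by $\mathsf v$ gives the same statement with $\mathsf p$ in place of $1-\mathsf p$. Adding the two and conjugating by $\mathsf u^{-1}$ proves (6) for $k+1$.

Now take $k=m$ and multiply (6) on the left by $\mathsf p$. Since $\mathsf p\mathsf n=\mathsf p\mathsf g=\mathsf p$, we get $\mathsf p(\mathsf t^m-\mathsf h)=0$. Conjugating by $\mathsf v$ and adding gives $\mathsf h=\mathsf t^m$. Thus $\mathsf w=\mathsf w_m=1$, so $2\mathsf y=0$ and $1=0$.

*3) A solution for $m\notin\mathcal N$:* Let $J$ have order two. The assignments $\mathsf w_m\mapsto\mathsf w_mJ$ and $J\mapsto J$ define an automorphism of the subgroup $\langle\mathsf w_m,J\rangle\cong\mathbb Z\times\mathbb Z_2$ of $G\times\langle J\rangle$. Form the corresponding HNN extension, with stable letter $\mathsf y$. The base group embeds in it [20], so $J$ is central and nontrivial. Cut its group von Neumann algebra down by $(1-J)/2$, and put $\mathsf h=\mathsf t^m$.

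Tensor this algebra with the crossed product of $\bigotimes_{\mathbb Z}M_2$ by the shift $\mathsf u$. Let $\mathsf p$ be a rank-one coordinate projection at site $0$, and let $\mathsf v$ be the bit flip there. With $\mathsf p_k=\mathsf u^k\mathsf p\mathsf u^{-k}$, the projections $\mathsf q_k=\mathsf p_k\prod_{0\le l<k}(1-\mathsf p_l)$, $k\geq0$, are orthogonal and sum to $1$. Put

$$\mathsf n=\sum_k2^{-k}\mathsf q_k,\qquad \mathsf g=\sum_k\mathsf t^k\mathsf q_k,\qquad \mathsf x=\sum_{k\ne m}\frac{\lambda(\mathsf t^k-\mathsf t^m)}{4(2^{-k}-\lambda)}\,\mathsf q_k .$$

These are contractions, because $|2^{-k}-\lambda|\ge\lambda/2$ for $k\ne m$. The operators $\mathsf n',\mathsf g'$ do not involve site $0$, and $(1-\mathsf p)\mathsf u\mathsf q_k\mathsf u^{-1}=\mathsf q_{k+1}$. Hence all the relations hold. ∎

### B. Proof of Corollaries 1 and 2

For each $n$, testing (1) requires finitely many comparisons of algebraic numbers. Positivity is therefore recursively enumerable, and a computable bound on $n$ would make it decidable. Corollary 1 follows by taking $\mathcal N$ to be the halting set.

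For Corollary 2, take $\mathcal N$ to be the even integers. The set $\{\lambda:C_{\rm K}(p_\lambda)=0\}$ contains $2^{-m}$ for odd $m$ and omits it for even $m$. It is thus not a finite union of points and intervals. By Wilkie's theorem [18], every subset of $\mathbb R$ defined by a formula as in Definition 3 is such a union. ∎

### C. Proof of Theorem 2

*1) The source:* Add two new letters $\sigma_1,\sigma_3$ to $\mathcal S$, with the single relation $\sigma_1\sigma_3+\sigma_3\sigma_1=0$. Collapse is preserved. So is orthonormal realizability, by tensoring with the Pauli matrices.

Let $\mathcal V$ be the real vector space spanned by formal products $s\cdot s'$, $s,s'\in\mathcal S_1$, modulo the *linear span* of the relations (2) and of

$$s\cdot1=1\cdot s,\qquad s\cdot s=1\cdot1 .$$

Extend the product bilinearly, and write $s$ for $s\cdot1$. The rule $t(s\cdot s')=\mathbf 1[s=s']$ defines a linear functional on $\mathcal V$. The elements $1,\sigma_1,\sigma_3,\sigma_1\cdot\sigma_3$ are linearly independent. We identify their span with $M_2(\mathbb R)$, on which $t$ is half the trace.

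The *ordinary symbols* and Eve's *labels* are

$$\mathcal U=\{1\}\cup\{(1\pm s)/2:s\in\mathcal S\},\qquad \mathcal Z=\{(u,v)\in\mathcal U^2:t(u\cdot v)>0\}.$$

Outside $\mathcal Z$ we have $u\cdot v=0$. For ordinary symbols, put

$$W(u,v,\cdot)=t(u\cdot v)\,\delta_{(u,v)} .$$

Define $E:\mathbb R^{\mathcal Z}\to\mathcal V$ by $E\delta_{(u,v)}=u\cdot v/t(u\cdot v)$. This map is onto, and

$$E[u,v]=u\cdot v,\qquad \operatorname{mass}(\rho)=t(E\rho).$$

Since $\sum_{u}u=(|\mathcal S|+1)1$, the vector $q=(|\mathcal S|+1)^{-2}\sum_{u,v}[u,v]$ is a strictly positive distribution with $Eq=1$.

Choose rational vectors $\kappa_0=0,\kappa_1,\dots,\kappa_R$ that span $\ker E$ and satisfy $|\kappa_i|\le q/2$ entrywise. Let $D=16|\mathcal U|$. Alice's alphabet is $\mathcal U$ together with *extra symbols* $(i,k)$, where $0\le i\le R$ and $0\le k<D$. Bob's alphabet is $\mathcal U$ together with extra symbols $k'$, where $0\le k'<D$. When exactly one of the two symbols is extra, $W$ treats it as the ordinary symbol $1$. When both are extra,

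$$W((i,k),k',\cdot)=\tfrac12\delta_{(1,1)}+\tfrac12q+\mathbf 1[k=k']\,\kappa_i. \tag{7}$$

This completes the definition of the source.

For part 3, let $E^0$ be the analogue of $E$ before (2) is imposed. Then $\ker E$ is spanned by $\ker E^0$ and the images of the relations (2) under a fixed rational right inverse of $E^0$. After a fixed scaling, these vectors can serve as the $\kappa_i$ for all $\lambda\in[0,1]$. They are affine in $\lambda$ and have mass zero, which proves part 3.

*2) Zero capacity:* Take an orthonormal realization. Use its $L^2$ space with the real inner product $\operatorname{Re}\tau(\alpha^*\beta)$, and let $\xi=1$. Let $A_u$ and $B_v$ be left multiplication by $u$ and right multiplication by $v$. Extra symbols act as the identity. Put $e_{(u,v)}=uv/\tau(uv)$.

If at least one symbol is ordinary, (3) is the Cauchy–Schwarz inequality for the positive operator $A_xB_y$. Summing it over ordinary pairs gives

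$$\sum_zq(z)\langle e_z,\eta\rangle^2\le\|\eta\|^2. \tag{8}$$

Let $\rho$ be one of the distributions (7). Then $\sum_z\rho(z)e_z=\xi$, since $E\rho=1$. Also $\rho\le q$ except at the label $(1,1)$, whose vector is $\xi$. Writing $\eta=\alpha\xi+\eta'$ with $\eta'\perp\xi$ and using (8),

$$\sum_z\rho(z)\langle e_z,\eta\rangle^2=\alpha^2+\sum_z\rho(z)\langle e_z,\eta'\rangle^2\le\alpha^2+\|\eta'\|^2 .$$

Thus (3) holds in every case, and Theorem 3 proves part 1.

*3) Sparse measures:* Suppose from now on that the presentation collapses. We use blocks with positions $0,1,\dots,n$, and apply $E$ position by position.

The *Pauli symbols* are $1$, $(1\pm\sigma_1)/2$ and $(1\pm\sigma_3)/2$. They span the symmetric $2\times2$ matrices. Let $o=(1+\sigma_3)/2=|0\rangle\langle0|$. Call a signed measure on $\mathcal Z^{n+1}$ *sparse* if, in each string of its support, positions $1,\dots,n$ carry pairs of Pauli symbols and at most four of these pairs differ from $(o,o)$.

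The purpose of the extra symbols is the following lemma, proved in Appendix B.

*Lemma 2:* Let $\rho$ be sparse with $E\rho=0$. There are functions $b_\epsilon\ge0$ and $f_\epsilon$ such that $b_\epsilon\to0$ and $[f_\epsilon,b_\epsilon]\to\rho$ as $\epsilon\to0$, while $[f_\epsilon,v]=0$ for every string $v$ of ordinary symbols.

*4) The tree:* In the free algebra on $\mathcal S$, the element $1$ is a linear combination of terms $w\,\varrho\,w'$, where $w,w'$ are words and $\varrho$ is a defining relation, possibly $s^2-1$. Let $L\ge2$ bound the degrees of these terms. Index the positions $1,\dots,n$ by all words of length at most $L$, including the empty word $\varnothing$.

The *nodes* are the sets $\{w\}$ and $\{w,ws\}$, where $s\in\mathcal S$. There are $N=2n-1$ of them. A node $i$ determines the basis vector $|i\rangle\in(\mathbb R^2)^{\otimes n}$ that has ones in the positions belonging to $i$. There are $N-1$ *links* $(i,i',s)$, namely

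$$(\{w\},\{w,ws\},s)\qquad\text{and}\qquad(\{w,ws\},\{ws\},1).$$

The ends of a link differ in one position. So for $\varsigma=\pm1$, the projection onto $|i\rangle-\varsigma|i'\rangle$ is a string of Pauli symbols, with at most two entries other than $o$.

For a link with $s\neq1$, form two strings, one for each $\varsigma$, by placing $(1+\varsigma s)/2$ in position $0$ and this projection in the other positions. For a link with $s=1$, form one string, using $\varsigma=1$ and the symbol $1$ in position $0$. Let $\mathcal C$ be the set of all these strings, and put

$$h=\sum_{c\in\mathcal C}\delta_c,\qquad f=\sum_{\text{nodes } i}\delta_{(1,\,|i\rangle\langle i|)},\qquad \mu=\sum_{c\in\mathcal C}[c,c].$$

The measures $\mu$, $[f,h]$, $[h,f]$ and $[f,f]$ are sparse. We have $u\cdot u=1\cdot u=u\cdot1$ for $u\in\mathcal U$, and each link vector lies in the span of the node vectors. Therefore

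$$E[f,h]=E[h,f]=E\mu,\qquad \operatorname{mass}(\mu)=\frac{N-1}{2^n},\qquad \operatorname{mass}[f,f]=\frac N{2^n}. \tag{9}$$

*5) Using the derivation:* Let $\mathcal R$ be the span of those measures $[c,v]$ and $[v,c]$ that are sparse, where $c\in\mathcal C$ and $v$ is an ordinary string. We claim that

$$E[f,f]=Er\quad\text{for some }r\in\mathcal R. \tag{10}$$

For nodes $i,j$ and $\nu\in\mathcal V$, write $\langle i,\nu,j\rangle=\nu\otimes|i\rangle\langle j|$. Let $\equiv$ denote congruence modulo $E\mathcal R$.

Fix a link $(i,i',s)$, a node $j$ and $m\in\mathcal S_1$. For any unit vector $\psi\in\mathbb R^2$ and any bit $j_l$, some symmetric matrix $V$ satisfies $|\psi\rangle\langle\psi|V=|\psi\rangle\langle j_l|$. In positions outside $i\cup i'\cup j$ we take $V=o$. At most four positions remain. Hence $E\mathcal R$ contains

$$(m+\varsigma\,s\cdot m)\otimes(|i\rangle-\varsigma|i'\rangle)\langle j|$$

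for each sign $\varsigma$ used with this link. Taking the difference over the two signs, or the single sign when $s=1$, gives the first congruence below. The second follows in the same way from the measures $[v,c]$:

$$\langle i',m,j\rangle\equiv\langle i,s\cdot m,j\rangle,\qquad \langle j,m,i'\rangle\equiv\langle j,m\cdot s,i\rangle .$$

Write $w$ for the node $\{w\}$. Passing through two consecutive links, we obtain

$$\langle ws,m,j\rangle\equiv\langle w,s\cdot m,j\rangle,\qquad \langle j,m,ws\rangle\equiv\langle j,m\cdot s,w\rangle. \tag{11}$$

In particular $\langle ws,1,w'\rangle\equiv\langle w,s,w'\rangle\equiv\langle w,1,w's\rangle$. So a suffix $w'$ can be moved from the left node to the right node, where it appears as the reversed word $\bar w'$. For $s,s'\in\mathcal S_1$ and a word $wss'w'$ of length at most $L$, this gives

$$\langle wss'w',1,\varnothing\rangle\equiv\langle wss',1,\bar w'\rangle\equiv\langle w,s\cdot s',\bar w'\rangle .$$

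Every defining relation holds in $\mathcal V$. The linear extension of $w\mapsto\langle w,1,\varnothing\rangle$ therefore sends each term $w\,\varrho\,w'$ into $E\mathcal R$. By the choice of $L$, we conclude that $\langle\varnothing,1,\varnothing\rangle\equiv0$.

Finally, (11) gives $\langle ws,1,ws\rangle\equiv\langle w,s\cdot s,w\rangle=\langle w,1,w\rangle$. The links with $s=1$ give $\langle i,1,i\rangle\equiv\langle ws,1,ws\rangle$ for $i=\{w,ws\}$. Thus

$$E[f,f]=\sum_i\langle i,1,i\rangle\equiv N\langle\varnothing,1,\varnothing\rangle\equiv0,$$

which is (10).

*6) Positive capacity:* Let $\omega$ be the indicator function of all ordinary strings. For $\theta>0$, put

$$a_0=b_0=h+\theta^2f+\theta^3\omega .$$

Then $\pi=[a_0,b_0]$ is strictly positive on $\mathcal Z^{n+1}$. By (9) and (10), the sparse measure

$$\rho=2\mu+2\theta^2r-[f,h]-[h,f]-2\theta^2[f,f]$$

satisfies $E\rho=0$. Put $\mu_1=[h,\omega]+[\omega,h]$ and $\mu_2=[f,\omega]+[\omega,f]$. Expanding the brackets,

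$$d:=[f,b_0]+[a_0,f]+\rho=2\mu+2\theta^2r+\theta^3\mu_2,\qquad \pi\ge\mu+\theta^3\mu_1+\theta^5\mu_2 .$$

The support of $r$ lies in that of $\mu_1$. Subadditivity of $\chi$ gives

$$\chi(d\,|\,\pi)\le4\operatorname{mass}(\mu)+4\theta\,\chi(r\,|\,\mu_1)+\theta\operatorname{mass}(\mu_2).$$

By (9), we can fix $\theta$ so small that $\chi(d\,|\,\pi)<4\operatorname{mass}[f,f]$.

Apply Lemma 2 to $\rho$. In (4), use the functions $a_0$, $b_0+b_\epsilon$, $f+f_\epsilon$ and $f$ as $a$, $b$, $f$ and $g$. The right side equals $4\operatorname{mass}[f,f]$ for every $\epsilon$. The left side tends to $\chi(d\,|\,\pi)$, because $\pi>0$. So (4) holds for small $\epsilon$. By continuity it still holds after a small positive constant is added to $a$ and to $b$. Theorem 4 now proves part 2. ∎

### D. Proof of Theorem 3

Tensor products of operator models are operator models, since inequalities between positive operators can be tensored. We may therefore let $x,y,z$ denote whole blocks.

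Fix weights $a,b\ge0$, real functions $\varphi(x),\gamma(y)$, and $\epsilon>0$. Put

$$B=\sum_yb(y)B_y,\qquad G=\sum_yb(y)\gamma(y)B_y,\qquad \psi=(B+\epsilon)^{-1}G .$$

Expanding $\sum_yb(y)(\gamma(y)-\psi)^*B_y(\gamma(y)-\psi)+\epsilon\psi^*\psi\ge0$ gives $G(B+\epsilon)^{-1}G\le\sum_yb(y)\gamma(y)^2B_y$. Hence, for every real $c$,

$$(c-\psi)^*B(c-\psi)\le\sum_yb(y)(c-\gamma(y))^2B_y+\epsilon c^2 .$$

Each $A_x$ is positive and commutes with all of these operators. Apply (3) with $\eta=(\varphi(x)-\psi)\xi$ and sum with weights $a(x)b(y)$. The result is

$$\sum_{x,y,z}a(x)b(y)W(x,y,z)\big(\varphi(x)-\langle e_z,\psi\xi\rangle\big)^2\le\sum_{x,y,z}a(x)b(y)W(x,y,z)\big(\varphi(x)-\gamma(y)\big)^2+O(\epsilon).$$

Thus, under the weights $a(x)b(y)W(x,y,z)$, Eve's least mean squared error for $\varphi(x)$ is at most Bob's.

We pass to entropies as in [16], [17]. Fix $b$, and let $p_a(z)$ and $q_a(y)$ be the marginals of these weights. Define

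$$\Delta(a)=\sum_zp_a(z)\log p_a(z)-\sum_yq_a(y)\log q_a(y).$$

For $a>0$, the second derivative of $\Delta$ in the direction $a\varphi$ is Bob's least squared error minus Eve's, which is nonnegative. So $\Delta$ is convex on the nonnegative orthant. It is also homogeneous of degree one, and is therefore subadditive.

In any two-way system, $\Pr(\Phi=\phi,K_a=k\,|\,x,y)$ factors as $a_{\phi,k}(x)b_\phi(y)$. With $b=b_\phi$, the inequality $\Delta(\sum_ka_{\phi,k})\le\sum_k\Delta(a_{\phi,k})$ states that

$$H(K_a|X_e^n,\Phi=\phi)\le H(K_a|X_b^n,\Phi=\phi).$$

We average over $\phi$ and use the Markov chain $K_a-(X_b^n,\Phi)-K_b$ to obtain the stated inequality. Fano's inequality and Definition 2 then give $C_{\rm K}=0$. ∎

### E. Proof of Theorem 4

Normalize $W$, and scale $(a,f)$ and $(b,g)$ so that $a,b\le1/4$. For small $\epsilon>0$, the functions $a_\pm=a\pm\epsilon f$ and $b_\pm=b\pm\epsilon g$ take values in $(0,1/2]$. Define

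$$F=\sum_z\sqrt{[a_+,b_+](z)\,[a_-,b_-](z)},\qquad \Gamma=\operatorname{mass}[a_+,b_-]\cdot\operatorname{mass}[a_-,b_+].$$

Let $M=\operatorname{mass}[a,b]$ and $Q=\operatorname{mass}[f,g]$, and let $\chi_0$ be the left side of (4). Expansion in $\epsilon$ gives

$$F=M+\epsilon^2(Q-\chi_0/2)+O(\epsilon^4),\qquad \sqrt\Gamma\le M-\epsilon^2Q .$$

Since $\chi_0<4Q$, we can fix $\epsilon$ so that $F^2>\Gamma>0$.

Take $2m$ blocks. Alice outputs a sign $S_a=\pm$ with probability $a_\pm^{\otimes m}\otimes a_\mp^{\otimes m}$, evaluated at her observations, and otherwise announces a rejection. Bob generates $S_b$ from $b_\pm$ in the same way. Let $c$ be the probability that neither rejects. The probability that neither rejects and $S_a\neq S_b$ is $2\Gamma^m$. By Fano's inequality,

$$c\,H(S_a|S_b,\text{no rejection})=O(m\Gamma^m).$$

Let $u_\pm$ be the measures on Eve's observations for the events $S_a=S_b=\pm$. The measure $\sqrt{u_+u_-}$ has mass $F^{2m}$. Under its normalization, $\Lambda=\log(u_+/u_-)$ is a sum of $m$ i.i.d. bounded symmetric variables. Jensen's inequality gives

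$$\sum\min(u_+,u_-)=F^{2m}\,\mathbb E\,e^{-|\Lambda|/2}\ge F^{2m}e^{-O(\sqrt m)} .$$

The left side is a lower bound on $c$ times Eve's error probability for $S_a$, given no rejection. That error probability is at most her conditional entropy of $S_a$. For large $m$, Eve's conditional entropy therefore exceeds Bob's. Repeating the procedure and applying the one-way coding theorem [2], [3] to the accepted signs gives a positive rate. ∎

## VI. Conclusions

We have shown that the feasibility of secret key generation with two-way discussion is undecidable and has no single-letter characterization, even on fixed alphabets. Explicit feasibility conditions must therefore be confined to special classes of sources. It remains open how small the alphabets in Theorem 1 can be.

## Appendix A
## Proof of Lemma 1

We apply three transformations. Each carries solutions to solutions, preserves the conclusion $1=0$, and is affine in the coefficients.

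*Step 1 (involutions).* For a contraction $x$, put

$$H=\begin{pmatrix}0&x\\x^*&0\end{pmatrix},\qquad s_x=\begin{pmatrix}H&\sqrt{1-H^2}\\\sqrt{1-H^2}&-H\end{pmatrix}.$$

Then $s_x$ is a self-adjoint unitary, and $I_4\otimes x=\sum_{k=1}^4E_{k1}s_xE_{2k}$. The matrix units $E_{kl}$ of $M_2\otimes M_2$ are fixed rational polynomials in four Pauli involutions.

Substitute this expression for every variable, treating the $s_x$ and the four Pauli involutions as letters with square $1$. Substitution is a unital homomorphism, so it preserves the conclusion $1=0$. The relations now have the form $\sum_wc_ww=0$, where the $w$ are words in involutions.

*Step 2 (degree two).* Introduce involutions $\zeta$, $D_s$ for each letter $s$, and $Y_w$ for each suffix $w$ of a word that occurs, including $\varnothing$. Impose

$$\zeta Y_\varnothing=-Y_\varnothing\zeta,\qquad \zeta D_s=D_s\zeta,\qquad (1-\zeta)(1-D_s)=0,\qquad Y_{sw}D_s=D_sY_w,$$

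and replace each old relation by $\sum_wc_w(1+\zeta)Y_w=0$. An old solution gives the new solution

$$\zeta=\begin{pmatrix}1&0\\0&-1\end{pmatrix},\qquad D_s=\begin{pmatrix}s&0\\0&1\end{pmatrix},\qquad Y_w=\begin{pmatrix}0&w\\w^*&0\end{pmatrix}.$$

In the new algebra, let $e=(1+\zeta)/2$, and let $D_w$ be the product of the $D_s$ along $w$. We have $eY_\varnothing=Y_\varnothing(1-e)$ and $(1-e)D_s=1-e$. Induction on $w$ then gives $eY_w=eD_wY_\varnothing$. So the elements $eD_s$ satisfy the old relations in the corner algebra with unit $e$. If those relations imply $1=0$, then $e=0$. It follows that $1-e=Y_\varnothing eY_\varnothing=0$ as well.

*Step 3 (orthonormality).* Let $\mathcal T$ consist of $1$ and the letters of Step 2. Each relation now reads $\sum_{s,s'\in\mathcal T}c(s,s')ss'=0$. Let $\mathcal G$ be the elementary abelian $2$-group with basis $\beta$, $\gamma_s$ and $\alpha_{ss'}$, where $s,s'\in\mathcal T$.

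The final letters are the elements of $\mathcal G\setminus\{1\}$, together with $\hat s$, $\ell_{ss'}$ and $r_{ss'}$. Impose the multiplication table of $\mathcal G$. Require that $\hat1$ and the elements of $\mathcal G$ commute with every letter. Impose also

$$\ell_{ss'}=(\alpha_{ss'}\gamma_s)\,\hat s,\qquad r_{ss'}=(\beta\alpha_{ss'}\gamma_{s'})\,\hat s',\qquad \sum_{s,s'}c(s,s')\,\ell_{ss'}r_{ss'}=0,$$

the last for each old relation. Each factor in parentheses is a single letter, so all relations other than the squares have the form (2).

The involutions $s^\sharp=(\gamma_1\hat1)(\gamma_s\hat s)$ satisfy $1^\sharp=1$ and $\ell_{ss'}r_{ss'}=\beta s^\sharp s'^\sharp$. They therefore obey the old relations, and the conclusion $1=0$ is preserved.

Given an old solution, tensor it with the group algebra of $\mathcal G\times\langle\vartheta\rangle$, where $\vartheta^2=1$. Represent $\gamma\in\mathcal G$ by $\gamma\otimes1$, and put

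$$\hat s=\vartheta\gamma_s\otimes s,\qquad \ell_{ss'}=\vartheta\alpha_{ss'}\otimes s,\qquad r_{ss'}=\vartheta\beta\alpha_{ss'}\otimes s' .$$

All the relations hold. The group components of the letters are distinct and nontrivial, so this realization is orthonormal. ∎

## Appendix B
## Proof of Lemma 2

Consider the four labels $(v,v)$ and $((1+\sigma_1)/2,v)$, with $v=(1\pm\sigma_3)/2$. Their images under $E$ form a basis of $M_2(\mathbb R)$. Extend them to a set $\mathcal B$ of labels whose images form a basis of $\mathcal V$. Every $\delta_z$ is a combination of the $\kappa_i$ and the measures $[u,v]$ with $(u,v)\in\mathcal B$. For a pair of Pauli symbols, only the first four labels of $\mathcal B$ are needed.

Expand $\rho$ in this way at every position, leaving the label $(o,o)$ unchanged. The terms with no factor $\kappa_i$ sum to zero, since $E\rho=0$ and the images of $\mathcal B$ are independent. So $\rho$ is a linear combination of products

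$$\bigotimes_{l\in T}\kappa_{i_l}\otimes\bigotimes_{l\notin T}[u_l,v_l],\qquad T\ne\emptyset. \tag{12}$$

For $l\ge1$ outside $T$, we have $v_l\in\{(1\pm\sigma_3)/2\}$, and $u_l=v_l=o$ for all but at most four such $l$. By linearity it suffices to realize each product (12), provided that $b_\epsilon$ does not depend on the product.

Call a string of ordinary symbols on the complement of a set $T'$ *admissible* if its entries in positions $l\ge1$ belong to $\{(1\pm\sigma_3)/2\}$. Assign distinct positive numbers $\theta(v')$ to the admissible strings $v'$. Let $y(T',k,v')$ be Bob's string that has the extra symbol $k$ on $T'$ and equals $v'$ elsewhere. Put

$$b_\epsilon=\sum_{T'\ne\emptyset}\ \sum_{k=0}^{D-1}\ \sum_{v'}\epsilon^{|T'|}\,\theta(v')^k\,\delta_{y(T',k,v')} .$$

For the product (12), and coefficients $\gamma_k$ to be chosen, put

$$f_\epsilon=\epsilon^{-|T|}\sum_{k=0}^{D-1}\gamma_k\bigotimes_{l\in T}\big(\delta_{(i_l,k)}-\delta_{(0,k)}\big)\otimes\bigotimes_{l\notin T}\delta_{u_l}.$$

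By (7), the difference $\delta_{(i,k)}-\delta_{(0,k)}$ produces $\kappa_i$ against Bob's extra symbol $k$, and zero against every other symbol. Hence $f_\epsilon$ gives zero against ordinary strings. Only the sets $T'\supseteq T$ contribute to $[f_\epsilon,b_\epsilon]$, and those with $T'\ne T$ contribute $O(\epsilon)$. With $\gamma(\theta)=\sum_k\gamma_k\theta^k$, we obtain

$$[f_\epsilon,b_\epsilon]=\sum_{v'}\gamma(\theta(v'))\bigotimes_{l\in T}\kappa_{i_l}\otimes\bigotimes_{l\notin T}[u_l,v'_l]+O(\epsilon).$$

If $l\geq1$ and $u_l=o$, then $[u_l,v'_l]=0$ unless $v'_l=o$. So at most $2^4|\mathcal U|=D$ strings $v'$ contribute, and $v=(v_l)$ is one of them. By interpolation, choose $\gamma$ of degree less than $D$ that equals $1$ at $\theta(v)$ and $0$ at the other contributing points. The limit is then (12). ∎
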